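\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\B{\mathbb B}
\def\L{{\cal L}}
\def\E{{\cal E}}
\def\q{{\bf q}}
\def\e{\epsilon}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Non-holomorphic stable minimal surfaces in flat spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} Stable minimal surfaces which are not holomorphic for any orthogonal complex structure are found in every flat torus of dimension $n\geq 5$. They are immersed and have genus five. Thus Micallef's holomorphicity theorem for four-dimensional tori fails in each higher dimension. A complete stable non-holomorphic minimal surface of genus one and finite total curvature is also given, in $\R^9$, so that Micallef's theorem on surfaces of genus zero is sharp as well. If branch points are admitted, such a surface exists in $\R^5$.

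\tableofcontents

\section{Introduction}

A closed oriented minimal surface in a flat torus $\R^n/\Lambda$ has the Weierstrass representation
\begin{equation}
X=\Re\int\omega\;,\qquad \la\omega,\omega\ra=0\;.
\label{W}
\end{equation}
Here $\omega$ is a $\C^n$-valued holomorphic differential on a compact Riemann surface $\L$, the real parts of its periods lie in $\Lambda$, and $\la\,,\ra$ is the complex bilinear scalar product. Complete minimal surfaces of finite total curvature in $\R^n$ are given by the same formula, with $\omega$ meromorphic and all periods imaginary. The map $X$ is an immersion if $\omega$ has no zeros. It is called {\it stable} if the second variation of area is nonnegative for all compactly supported variations.

We call the surface {\it holomorphic} if the span of its tangent planes has an orthogonal complex structure for which $X$ is a holomorphic map. In that case $\omega$ takes values in an isotropic subspace, so that
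\begin{equation}
\la\omega(P),\omega(Q)\ra=0\qquad\mbox{for all } P,Q\in\L\;.
\label{iso}
\end{equation}
Holomorphic surfaces are stable by Wirtinger's inequality. The Bernstein problem in higher codimension asks when the converse is true.

Micallef \cite{M1,M2} proved the converse in two situations:
\begin{itemize}
\item in dimension $n\leq4$, for any genus, both in flat tori and in Euclidean space;
\item for complete surfaces of finite total curvature and genus zero, in any dimension.
\end{itemize}
Some restriction is needed. Arezzo and Micallef \cite{AM} found non-holomorphic stable surfaces in flat tori, the smallest of which has dimension eight. Arezzo, Micallef and Pirola \cite{AMP} found a complete example of genus two in a Euclidean space of high dimension. In genus one, Fraser and Schoen \cite{FS} proved holomorphicity under the stronger assumption that all finite coverings of the surface are stable. As far as we know, it has remained open whether the first of Micallef's theorems extends to tori of dimension five or six, and whether the second extends to genus one. We answer both questions in the negative.

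\begin{theorem}
\label{thm-tori}
Let $n\geq5$ and let $\Lambda\subset\R^n$ be any lattice. The torus $\R^n/\Lambda$ contains immersed minimal surfaces of genus five which are stable and not holomorphic. They are local minima of area, and all their Jacobi fields come from translations. For $n\leq10$ they can be chosen so that their tangent planes span $\R^n$.
\end{theorem}

Together with \cite{M2}, this shows that all closed oriented stable minimal surfaces in a given flat torus are holomorphic if and only if its dimension is at most four.

\begin{theorem}
\label{thm-one}
{\rm (a)} There is a complete immersed minimal surface in $\R^9$ of genus one, with one end and total curvature $-16\pi$, which is stable and not holomorphic.

{\rm (b)} There is a complete branched minimal surface in $\R^5$ of genus one and finite total curvature which is not holomorphic and is stable under all variations supported away from its branch points.
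\end{theorem}

In particular, the assumption on coverings in \cite{FS} cannot be dropped.

Our starting point is an observation of Shramchenko \cite{Sh}, made in the theory of Frobenius manifolds. The canonical bidifferential $W$ of a Riemann surface has deformations $W_\q$, normalized by constant complex combinations of $a$- and $b$-periods, and all of them obey the same variational formulas. We use this freedom to fit the normalization to the Dirichlet energy. Our surface is a necklace of four square tori joined by thin necks. On each torus we freeze $\q$ at the value for which $W_\q$ is the Schiffer kernel, and on the necks we keep the usual normalization. The resulting period matrix is holomorphic up to the nodal curve, the energy has a simple expression in terms of it, and its second order terms are values of $W_\q$. The Schiffer kernel of a square torus vanishes between a vertex and the centre of the square. Placing the necks at these points makes the Hessian of the energy positive in all directions except those which slide the necks. In dimension five only three real sliding directions survive at leading order, and a suitable position of the four planes makes the Hessian positive on them too.

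Several other ingredients are known. The energy on Teichm\"uller space was applied to minimal surfaces in tori in \cite{AM,Ej}. Constructing minimal surfaces by opening nodes is due to Traizet \cite{Tr}, and expansions of periods near a nodal curve, in the usual normalization, go back to Fay and Yamada \cite{Fay,Ya}. Our stability criterion is a form of the comparison between area and energy in \cite{EM}; a related inequality involving the Beurling transform appears in \cite{MS}. The product of a quadric with the Schiffer kernel, which enters the criterion, is the second fundamental form of the period map \cite{CFG}.

Section \ref{SectKernels} recalls the bidifferentials and gives two sufficient conditions for stability. Theorem \ref{thm-tori} is proved in Section \ref{SectTori}, and Theorem \ref{thm-one} in Section \ref{SectOne}.

\section{Bidifferentials and the second variation of area}
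\label{SectKernels}

\subsection{Bidifferentials on Riemann surfaces}

Fix a canonical basis $\{a_k,b_k\}$ of cycles on $\L$. Let $\nu_k$ be the normalized holomorphic differentials and $\B$ their matrix of $b$-periods. Let $W$ be the symmetric bidifferential with zero $a$-periods whose only singularity is a double pole of biresidue $1$ on the diagonal. For a symmetric matrix $\q$ put, following \cite{Sh},
\[
W_\q(P,Q)=W(P,Q)-2\pi i\sum_{k,l}(\B+\q)^{-1}_{kl}\,\nu_k(P)\nu_l(Q)\;.
\]
This bidifferential has the same pole as $W$ and is annihilated by $\oint_a+\,\q^{-1}\oint_b$. On a given surface, the value $\q=-\bar\B$ yields the Schiffer kernel $\Omega$. The Bergman kernel is
\[
B(P,\bar Q)=\pi\sum_{k,l}(\Im\B)^{-1}_{kl}\,\nu_k(P)\overline{\nu_l(Q)}\;.
\]
Neither $\Omega$ nor $B$ depends on the basis of cycles.

In surface integrals we write tensors by their coefficients in a local coordinate $z$ and integrate against Lebesgue measure. A smooth $(0,1)$-form has a decomposition $F\,d\bar z=\bar\partial\varphi+\bar h$ with $h$ a holomorphic differential. The classical properties of the two kernels \cite{SS} are
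\begin{equation}
\varphi_z(P)=-\frac1\pi\,{\rm p.v.}\!\int\Omega(P,Q)F(Q)\;,\qquad
\|h\|^2=\frac1\pi\iint B(P,\bar Q)F(P)\overline{F(Q)}\;.
\label{SB}
\end{equation}

On a torus with flat coordinate $z$ we have $W_\q=(\wp(z-w)+{\rm const})\,dz\,dw$ and $B=\kappa\,dz\,d\bar w$, where $\kappa=\pi/{\rm Area}$. If the torus is square or hexagonal, its rotational symmetry and the Legendre relation give
\begin{equation}
\Omega=\wp(z-w)\,dz\,dw\;,\qquad \oint\wp\,dz=-\kappa\,\overline{\oint dz}
\label{torus}
\end{equation}
for every cycle.

\subsection{Stability criterion}

Write $\omega=f\,dz$, so that $X_z=f/2$. The area density of any map $X$ is $2\,(|X_z|^4-|\la X_z,X_z\ra|^2)^{1/2}$. Let $\eta$ be a smooth $\R^n$-valued function supported away from the zeros and poles of $\omega$. Expanding the density, we see that the variation $X+\e\eta$ changes the area by $2\e^2I(\eta)+O(\e^3)$, where
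\begin{equation}
I(\eta)=\int\left(|\eta_z|^2-2\,\frac{|\la\eta_z,f\ra|^2}{|f|^2}\right).
\label{I}
\end{equation}
The form $I$ makes sense for any periods of $\omega$, and it does not change when $\omega$ is multiplied by a meromorphic function.

\begin{proposition}
\label{prop-crit}
Let $\omega$ be meromorphic with $\la\omega,\omega\ra=0$. Suppose that
\begin{multline}
\left|\iint\Omega(P,Q)\,\la\omega(P),\omega(Q)\ra\,\mu(P)\mu(Q)\right|\\
\leq\iint B(P,\bar Q)\,\la\omega(P),\overline{\omega(Q)}\ra\,\mu(P)\overline{\mu(Q)}
\label{crit}
\end{multline}
for every smooth Beltrami differential $\mu$ supported away from the zeros and poles of $\omega$. Then $I\geq0$.
\end{proposition}

The left integrand is regular on the diagonal: the symmetric form $\la\omega(P),\omega(Q)\ra$ vanishes there, and hence vanishes to second order.

{\it Proof.} Given $\eta$, put $\mu=\overline{\la\eta_z,f\ra}/|f|^2$ and $F=\mu f$. Then $I(\eta)=\|\eta_z\|^2-2J$, where
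\[
J=\|F\|^2=\int\la F,\eta_z\ra\;.
\]
Decompose $F\,d\bar z=\bar\partial\varphi+\bar h$ componentwise. By Stokes' formula,
\[
J=\int\la\varphi_{\bar z},\eta_z\ra=\frac14\int\la\nabla\varphi,\nabla\eta\ra\;.
\]
Since $J$ and $\eta$ are real, we may replace $\varphi$ by $\Re\varphi$ in the last integral. Thus $J\leq\|(\Re\varphi)_z\|\,\|\eta_z\|$. Using $\|\varphi_z\|=\|\varphi_{\bar z}\|$, we also have
\[
2\,\|(\Re\varphi)_z\|^2=\|\varphi_{\bar z}\|^2+\Re\!\int\la\varphi_z,\varphi_{\bar z}\ra
=J-\|h\|^2+\Re\!\int\la\varphi_z,F\ra\;.
\]
By (\ref{SB}) and (\ref{crit}) the right side is at most $J$. Hence $2J^2\leq J\,\|\eta_z\|^2$, and $I(\eta)\geq0$. $\Box$

\subsection{Energy on Teichm\"uller space}

Let $\Sigma$ be a closed oriented surface and $c\in H^1(\Sigma,\R^n)$. For a point $\L$ of its Teichm\"uller space, let $\E_c(\L)$ be the squared $L^2$-norm of the harmonic representative of $c$. This is a smooth function of $(c,\L)$.

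\begin{proposition}
\label{prop-energy}
Let $c\in H^1(\Sigma,\Lambda)$, and let $\L$ be a critical point of $\E_c$ with positive definite Hessian. Suppose that the holomorphic differential $\omega$ on $\L$ with $[\Re\omega]=c$ has no zeros. Then $X=\Re\int\omega$ is a minimal immersion into $\R^n/\Lambda$ and a local minimum of area. Its only Jacobi fields are the normal parts of constant vectors.
\end{proposition}

{\it Proof.} By the Rauch formula, the differential of $\E_c$ is represented by a nonzero multiple of the quadratic differential $\la\omega,\omega\ra$. Hence (\ref{W}) holds. A nearby immersion $X'$ induces a nearby complex structure $\L'$, and $[dX']=c$. Therefore
\[
2\,{\rm Area}(X')=\int_{\L'}|dX'|^2\geq\E_c(\L')\geq\E_c(\L)=2\,{\rm Area}(X)\;.
\]
If $I(\eta)=0$, these inequalities show that $X+\e\eta$ has zero velocity in Teichm\"uller space. After adding a tangential field to $\eta$, which does not affect $I$, the variation preserves the conformal structure to first order. This means $\la\eta_z,f\ra=0$, and then $\eta$ is constant by (\ref{I}). $\Box$

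\section{Stable surfaces in flat tori}
\label{SectTori}

\subsection{Necklaces of four tori}

In this section the indices $j,k$ belong to $\Z/4\Z$. For small $s,u,t\in\C^4$ let $E_j$ be the torus with coordinate $z_j$ and periods $1+s_j$ and $i(1-s_j)$. Mark on it the points $0$ and
\[
p_j=\tfrac12\big(1+s_j+i(1-s_j)\big)+u_j\;.
\]
Join $p_j\in E_j$ to $0\in E_{j+1}$ by the neck
\begin{equation}
xy=t_j\;,\qquad x=z_j-p_j\;,\quad y=z_{j+1}\;,
\label{neck}
\end{equation}
where $|x|$ and $|y|$ are less than a fixed small radius. We get a curve $\L(s,u,t)$ of arithmetic genus five.

We use two standard facts about this construction (see \cite{ACG}, Chapters X and XI). First, where all $t_j\neq0$, the twelve parameters are local coordinates on Teichm\"uller space. Second, the regular differentials form a holomorphic vector bundle of rank five over the whole parameter space. On the neck (\ref{neck}), a holomorphic section of this bundle is $dx/x$ times a holomorphic function of $x$, $y$ and the parameters.

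Let $a_j,b_j$ be the sides of the period parallelogram of $E_j$ centred at $p_j/2$. Let $\delta$ encircle a neck; the four necks are homologous. Let $\gamma$ go around the necklace along the segments $[0,p_j]$. These ten cycles form a canonical basis. Denote by $\chi_j$ the cohomology class with periods $1,i$ on $a_j,b_j$, and by $\theta$ the class with period $1$ on $\gamma$, all other periods being zero.

We normalize by $\q=i$ on each torus and in the usual way on $\delta$. That is, we define regular differentials $v_1,\dots,v_4$ by
\[
\frac12\left(\oint_{a_k}-\,i\oint_{b_k}\right)v_j=\delta_{jk}\;,\qquad\oint_\delta v_j=0\;.
\]
These five functionals are independent on the regular differentials at $t=0$. Hence the $v_j$ exist and depend holomorphically on $(s,u,t)$. Their classes are
\begin{equation}
[v_j]=\chi_j+\sum_kZ_{jk}\,\bar\chi_k+w_j\,\theta\;,
\label{class}
\end{equation}
and the matrix $Z$ is symmetric by the Riemann bilinear relations.

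\subsection{Variational formulas}

Write the bidifferential $W_\q$ of $E_j$, with $\q=i$, as $K_j(z-z')\,dz\,dz'$. The function $K_j$ is the $\wp$-function of $E_j$ plus a constant which is holomorphic in $s_j$. The class of $K_j(z-z')\,dz$ is a multiple of $\bar\chi_j$, and the Legendre relation gives
\begin{equation}
[K_j(z-z')\,dz]=-\pi\bar\chi_j\;.
\label{Kclass}
\end{equation}
Put $k_j=K_j(p_j)$. At $s_j=0$ this $W_\q$ is the Schiffer kernel of the square torus, so $K_j=\wp$ by (\ref{torus}). At the point $(1+i)/2$ we have $\wp=\wp'=0$ and $\wp''=-g_2/2$, where $g_2>0$ is the invariant of the lattice $\Z+i\Z$. Thus
\begin{equation}
k_j=-\tfrac14\,g_2\,u_j^2+O(u_j^4)\qquad\mbox{at } s_j=0\;.
\label{k}
\end{equation}

Below, $O(t^m)$ denotes a holomorphic function of $(s,u,t)$ which vanishes to order $m$ along $t=0$.

\begin{lemma}
\label{lemma-var}
The matrix $Z$ satisfies $Z(s,-u,t)=Z(s,u,t)$. Moreover,
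\begin{gather*}
Z_{jj}=s_j+O(t^2)\;,\qquad Z_{j,j+1}=\pi t_j+O(t^2)\;,\qquad w_j=p_j+O(t)\;,\\
Z_{j,j+2}=-\pi\,(t_jt_{j+1}k_{j+1}+t_{j+2}t_{j+3}k_{j+3})+O(t^3)\;.
\end{gather*}
For small parameters with all $t_j\neq0$, the differentials $v_j$ have no common zero.
\end{lemma}

{\it Proof.} Changing the signs of all $z_j$ gives an isomorphism $\L(s,u,t)\to\L(s,-u,t)$. It preserves $\delta$ and reverses $a_j,b_j$ modulo $\delta$. Hence it takes $v_j$ to $-v_j$, and $Z$ is even in $u$.

Since $\oint_\delta v_j=0$, on the $k$-th neck we can write $v_j=\phi(x)\,dx+\psi(y)\,dy$, where $\phi$ and $\psi$ are holomorphic in their arguments and in the parameters. In the coordinate $y$ the first term is
\[
\phi(t_k/y)\,d(t_k/y)=-t_k\phi(0)\frac{dy}{y^2}-t_k^2\phi'(0)\frac{dy}{y^3}-\dots\;,
\]
and the second term has the same form in the coordinate $x$. Expand $v_j$ in powers of $t$ on each torus. Every coefficient is a meromorphic differential whose polar parts are given by coefficients of lower order. The normalization then determines it.

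The term of order zero is $dz_j$ on $E_j$ and vanishes on the other tori. The term of order one vanishes on $E_j$ and $E_{j+2}$, and equals
\[
-t_jK_{j+1}(z)\,dz\ \mbox{ on } E_{j+1}\;,\qquad
-t_{j+3}K_{j+3}(z-p_{j+3})\,dz\ \mbox{ on } E_{j+3}\;.
\]
Consequently, the term of order two on $E_{j+2}$ is
\[
t_jt_{j+1}k_{j+1}\,K_{j+2}(z)\,dz+t_{j+2}t_{j+3}k_{j+3}\,K_{j+2}(z-p_{j+2})\,dz\;.
\]
The formulas for $Z$ now follow from (\ref{Kclass}). The integral of $\phi\,dx+\psi\,dy$ across a neck is holomorphic in the parameters. Hence so is $w_j$, and at $t=0$ it equals $\int_0^{p_j}dz_j$.

Finally, let $t\to0$. On the part of $E_j$ outside the necks, $v_j$ tends uniformly to $dz_j$. On the $j$-th neck, the pair $(v_j,v_{j+1})$ is obtained from $(dx,dy)$ by a matrix which tends uniformly to the identity. So there is no common zero. $\Box$

\subsection{Energy of a necklace}

We consider classes with zero period on $\delta$:
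\[
c=\Re\sum_j\zeta_j\chi_j+c_0\,\theta\;,\qquad\zeta_j\in\C^5\;,\quad c_0\in\R^5\;.
\]
We regard $\zeta$ as a $4\times5$ matrix with rows $\zeta_j$, and extend $\la\,,\ra$ and $|\cdot|$ to such matrices entrywise. For small $Z$ define a matrix $\xi$, a vector $m\in\R^5$ and a number $\E'$ by
\begin{equation}
\xi+\overline{Z\xi}=\zeta\;,\qquad m=c_0-\Re\sum_j\xi_jw_j\;,\qquad\E'=|\xi|^2-|Z\xi|^2\;.
\label{xi}
\end{equation}
They are real analytic in all the parameters, including at $t=0$.

\begin{lemma}
\label{lemma-energy}
Let $\|\theta\|$ be the $L^2$-norm of the harmonic representative of $\theta$. Then
\begin{gather}
\E_c=\E'+\|\theta\|^2\,|m|^2\;,\label{split}\\
d\E'=-2\,\Re\sum_{j,k}\la\xi_j,\xi_k\ra\,dZ_{jk}\qquad\mbox{for fixed }\zeta\;,\label{first}\\
\E'=|\zeta|^2-2\,\Re\la\zeta,Z\zeta\ra+2\,|Z\zeta|^2+O(|Z|^3)\;.\label{second}
\end{gather}
If all $t_j=\e>0$, then $\|\theta\|^2\geq{\rm const}/|\log\e|$.
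\end{lemma}

{\it Proof.} Denote the harmonic representative of $\theta$ by the same letter. By (\ref{class}) and (\ref{xi}), the harmonic representative of $c$ is $\Re\sum\xi_jv_j+m\theta$. For any holomorphic differential $v$ we have $\int\theta\wedge v=\pm\oint_\delta v$. Thus the two summands are orthogonal. The first has squared norm $\E'$ by the bilinear relations, which proves (\ref{split}).

Put $\xi'=Z\xi$. Then $d\xi=-\overline{d\xi'}$, so
\[
d\E'=2\,\Re\big(\la\xi',d\xi\ra-\la\xi,d\xi'\ra\big)=-2\,\Re\la\xi,dZ\,\xi\ra
\]
by the symmetry of $Z$. Formula (\ref{second}) follows from $\xi=\zeta-\overline{Z\zeta}+\bar ZZ\zeta+O(|Z|^3)$.

For the last claim take a holomorphic family of regular differentials $v$ with $\oint_\delta v=1$. It is bounded outside the necks and is a bounded multiple of $dx/x$ on them. Hence $\|v\|^2=O(|\log\e|)$. Apply the Cauchy--Schwarz inequality to $|\int\theta\wedge v|=1$. $\Box$

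\subsection{Position of the four planes}

The limiting planes of the four tori will be given by the vectors
\begin{equation}
\begin{aligned}
\xi^0_1&=(1,\,0,\,1,\,i\sqrt3,\,1)\;,&\qquad\xi^0_2&=(0,\,\sqrt2,\,-2i,\,\sqrt3,\,-i)\;,\\
\xi^0_3&=(1,\,0,\,-1,\,-i\sqrt3,\,-1)\;,&\xi^0_4&=(0,\,\sqrt2,\,2i,\,-\sqrt3,\,i)\;.
\end{aligned}
\label{planes}
\end{equation}
They are linearly independent over $\C$, and
\begin{equation}
\la\xi^0_j,\xi^0_j\ra=\la\xi^0_j,\xi^0_{j+1}\ra=0\;,\qquad\la\xi^0_1,\xi^0_3\ra=2\;,\qquad\la\xi^0_2,\xi^0_4\ra=4\;.
\label{gram}
\end{equation}
For $u\in\C^4$ put
\[
\ell(u)=\Re\sum_j\xi^0_ju_j\in\R^5\;,\qquad
R(u)=-\pi g_2\,\Re\big(4(u_1^2+u_3^2)+2(u_2^2+u_4^2)\big)\;.
\]

\begin{lemma}
\label{lemma-planes}
For some $\lambda>0$ the real quadratic form $R+\lambda|\ell|^2$ on $\C^4$ is positive definite.
\end{lemma}

{\it Proof.} By compactness of the unit sphere, it suffices to show that $R$ is positive definite on the kernel of $\ell$. With $\alpha=u_1-u_3$ and $\beta=u_2-u_4$ we have
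\[
\sum_j\xi^0_ju_j=\big(u_1+u_3,\ \sqrt2\,(u_2+u_4),\ \alpha-2i\beta,\ i\sqrt3\,(\alpha-i\beta),\ \alpha-i\beta\big)\;.
\]
The last two components are both imaginary only if $\alpha=i\beta$. The kernel is therefore given by
\[
u_1+u_3=ir_1\;,\quad u_2+u_4=ir_2\;,\quad\alpha=ir_3\;,\quad\beta=r_3\;,\qquad r\in\R^3\;.
\]
On it $4(u_1^2+u_3^2)=-2r_1^2-2r_3^2$ and $2(u_2^2+u_4^2)=r_3^2-r_2^2$. Hence $R=\pi g_2\,(2r_1^2+r_2^2+r_3^2)$. $\Box$

\subsection{Nondegenerate minimum of the energy}

Let $\L_\e$ be the necklace with $s=u=0$ and all $t_j=\e>0$.

\begin{proposition}
\label{prop-min}
For small $\e$ there are vectors $\xi^\e_j\in\C^5$, tending to $\xi^0_j$ as $\e\to0$, with the following property. If $\omega=\sum\xi^\e_jv_j$ on $\L_\e$ and $c=[\Re\omega]$, then $\L_\e$ is a critical point of $\E_c$ with positive definite Hessian.
\end{proposition}

{\it Proof.} We first look for a symmetric matrix $G^\e$ with $G^\e_{13}=2$, $G^\e_{24}=4$ and
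\begin{equation}
\sum_{j,k}G^\e_{jk}\,dZ_{jk}=0\qquad\mbox{at }\L_\e\;.
\label{conormal}
\end{equation}
The $u$-components of this equation hold because $Z$ is even in $u$. The other eight components form a linear system for the eight entries $G^\e_{jj}$, $G^\e_{j,j+1}$. By Lemma \ref{lemma-var}, at $\e=0$ this system reads $G_{jj}=0$, $2\pi G_{j,j+1}=0$. So it is solvable for small $\e$, and $G^\e$ tends to the Gram matrix (\ref{gram}). The map $\xi\mapsto\xi\xi^T$ to symmetric matrices is a submersion at the rank four matrix $\xi^0$. Hence there are $\xi^\e\to\xi^0$ with $\la\xi^\e_j,\xi^\e_k\ra=G^\e_{jk}$.

For the corresponding class $c$ we have $\xi=\xi^\e$ and $m=0$ at $\L_\e$, and $\zeta\to\xi^0$ as $\e\to0$. By (\ref{split}), (\ref{first}) and (\ref{conormal}), $\L_\e$ is a critical point.

Denote by $\sigma\in\C^8$ the increment of $(s,t)$. Since $\E'$ is even in $u$, the quadratic part of $\E_c$ at $\L_\e$ has the form
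\begin{equation}
P_\e(\sigma)+R_\e(u)+\|\theta\|^2\,|dm(\sigma)+dm(u)|^2\;,
\label{hess}
\end{equation}
where $P_\e+R_\e$ is the quadratic part of $\E'$. We find the limit of each term.

{\bf 1.} The form $P_\e$ tends to the quadratic part in $(s,t)$ of (\ref{second}) at the origin, with $\zeta=\xi^0$. By (\ref{gram}),
\[
\la\xi^0,Z\xi^0\ra=4Z_{13}+8Z_{24}\;.
\]
This vanishes to third order at the origin, because all $k_j$ vanish there. Thus the limit is $2\,|dZ(\sigma)\,\xi^0|^2$. It is positive definite, since $\sigma\mapsto dZ(\sigma)$ is injective by Lemma \ref{lemma-var} and $\xi^0$ has rank four.

{\bf 2.} Let $Z^{(2)}(u)$ be the quadratic part of $Z$ in $u$ at $\L_\e$. There is no linear part, so (\ref{first}) gives
\[
R_\e(u)=-2\,\Re\sum_{j,k}G^\e_{jk}Z^{(2)}_{jk}(u)\;.
\]
The entries $Z^{(2)}_{jj}$ and $Z^{(2)}_{j,j+1}$ are $O(\e^2)$, and their coefficients in this sum tend to zero. By Lemma \ref{lemma-var} and (\ref{k}),
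\[
Z^{(2)}_{13}=\tfrac14\pi g_2\,\e^2(u_2^2+u_4^2)+O(\e^3)\;,\qquad
Z^{(2)}_{24}=\tfrac14\pi g_2\,\e^2(u_1^2+u_3^2)+O(\e^3)\;.
\]
Hence $\e^{-2}R_\e\to R$.

{\bf 3.} We have $|dm(\sigma)|\leq{\rm const}\,|\sigma|$ uniformly in $\e$. Also $dm(u)\to-\ell(u)$, because $\xi$ is even in $u$ and $w_j=p_j+O(t)$.

Take $\lambda$ from Lemma \ref{lemma-planes}. By Lemma \ref{lemma-energy}, $\|\theta\|^2\geq2\lambda\e^2$ for small $\e$. Using $2|A+A'|^2\geq|A|^2-2|A'|^2$, we bound (\ref{hess}) from below by
\[
\Big(P_\e(\sigma)-2\lambda\e^2|dm(\sigma)|^2\Big)+\e^2\Big(\e^{-2}R_\e(u)+\lambda\,|dm(u)|^2\Big)\;.
\]
The two brackets tend to positive definite forms in $\sigma$ and in $u$, respectively. $\Box$

\vspace{0.2cm}
{\it Proof of Theorem \ref{thm-tori}.} Fix a small $\e$ and take $\omega$ and $c$ from Proposition \ref{prop-min}. The vectors $\xi^\e_j$ are independent and the $v_j$ have no common zero, so $\omega$ has no zeros. Moreover,
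\[
\la\omega(P),\omega(Q)\ra=\sum_{j,k}G^\e_{jk}\,v_j(P)v_k(Q)\not\equiv0\;.
\]

Embed $\R^5$ isometrically in $\R^n$. By the implicit function theorem, for every $c'\in H^1(\Sigma,\R^n)$ near $c$ the function $\E_{c'}$ has a critical point near $\L_\e$ with positive definite Hessian. The corresponding differential $\omega'$ is close to $\omega$. Hence it has no zeros and violates (\ref{iso}).

Classes with periods in $\Lambda\otimes\mathbb Q$ are dense, and those whose periods span a subspace of dimension $\min(n,10)$ form an open dense set. Choose $c'$ with both properties, and a positive integer $N$ with $Nc'\in H^1(\Sigma,\Lambda)$. Since $\E_{Nc'}=N^2\E_{c'}$, Proposition \ref{prop-energy} applies to $N\omega'$ and gives the required surface. $\Box$

\section{Complete surfaces of genus one}
\label{SectOne}

\subsection{The criterion on the hexagonal torus}

Let $\L$ be the hexagonal torus with $g_2=0$ and $g_3=28$. Put $e_0=1$, $e_2=\wp$ and $e_{k+1}=-e_k'/k$ for $k\geq2$. The functions $e_0,e_2,\dots,e_d$ form a basis of the elliptic functions whose only pole is at $0$ and has order at most $d$. Under $z\mapsto e^{\pi i/3}z$ the function $e_k$ is multiplied by $e^{-\pi ik/3}$; we say that it has weight $k$ modulo $6$. From $\wp=z^{-2}+z^4+\frac1{13}z^{10}+\dots$ we get
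\begin{align*}
e_3&=z^{-3}-2z^3+\dots\;,& e_4&=z^{-4}+2z^2+\dots\;,\\
e_5&=z^{-5}-z+\dots\;,& e_6&=z^{-6}+\tfrac15+\tfrac{42}{13}z^6+\dots\;,\\
e_7&=z^{-7}-\tfrac{42}{13}z^5+\dots\;,& e_8&=z^{-8}+\tfrac{30}{13}z^4+\dots\;.
\end{align*}
Comparing polar parts and constant terms gives the identities
\begin{equation}
\begin{gathered}
e_3^2=e_2e_4-7\;,\qquad e_3e_5=e_8-3e_2\;,\qquad e_4^2=e_8+4e_2\;,\\
e_6e_8-e_7^2=\tfrac15e_8+12e_2\;,\qquad e_3e_6-e_2e_7=-\tfrac{14}5e_3\;.
\end{gathered}
\label{ids}
\end{equation}

Let $f=\sum_{k\leq d}f_ke_k$ with $f_k\in\C^n$ and $\la f,f\ra=0$. The product
\begin{equation}
S(z,w)=\wp(z-w)\,\la f(z),f(w)\ra
\label{S}
\end{equation}
has no pole on the diagonal. Hence $S=\sum_{j,k\leq d}S_{jk}\,e_j(z)e_k(w)$ with a symmetric matrix $S_{jk}$. Put $\mu_k=\int\mu\,e_k$ and $f[\mu]=\sum f_k\mu_k$. By (\ref{torus}), condition (\ref{crit}) for $\omega=f\,dz$ becomes
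\begin{equation}
\Big|\sum_{j,k}S_{jk}\,\mu_j\mu_k\Big|\leq\kappa\,|f[\mu]|^2\;.
\label{crit1}
\end{equation}

We build $f$ from pairs of components
\[
[a,b]=\Big(\frac{a+b}2\,,\ \frac{a-b}{2i}\Big)\;.
\]
They satisfy $\la[a,b],[a',b']\ra=\frac12(ab'+a'b)$ and $|[a,b]|^2=\frac12(|a|^2+|b|^2)$, and $\Re[a,b]=0$ if and only if $a+\bar b=0$. The classical Goursat transformation $[a,b]\mapsto[Na,b/N]$ preserves $S$ and changes the right side of (\ref{crit1}).

\subsection{Immersed surface in $\R^9$}

{\it Proof of Theorem \ref{thm-one} (a).} For $N\geq1$ let
\begin{multline*}
f=\Big(\sqrt{504/\kappa}\,\big[\kappa,\ e_2+\tfrac7{36}e_8\big],\ \
\big[Ne_8,\ 35e_6/N\big],\\
\big[Ne_5,\ 72e_3/N\big],\ \ \big[N^2e_4,\ -177e_4/N^2\big],\ \ i\sqrt{35}\,e_7\Big)\;.
\end{multline*}
By (\ref{ids}),
\[
\la f,f\ra=504e_2+98e_8+35(e_6e_8-e_7^2)+72e_3e_5-177e_4^2=0\;.
\]
The differentials $e_k\,dz$ with $k\geq3$ are exact, and the periods of the first pair are imaginary by (\ref{torus}). The first pair never vanishes, and $f$ has a single pole, of order $8$. Thus (\ref{W}) with $\omega=f\,dz$ defines a complete minimal immersion of $\L\setminus\{0\}$ in $\R^9$. Its Gauss map has degree $8$, so its total curvature is $-16\pi$.

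We have $\la f(z),f(w)\ra=\sum_kq_k(z)e_k(w)$, where the $q_k$ do not depend on $N$ and
\begin{gather*}
q_2=252\;,\qquad q_3=36e_5\;,\qquad q_4=-177e_4\;,\qquad q_5=36e_3\;,\\
q_6=\tfrac{35}2e_8\;,\qquad q_7=-35e_7\;,\qquad q_8=49+\tfrac{35}2e_6\;.
\end{gather*}
In particular, (\ref{iso}) fails. This function has weight $2$ under simultaneous rotation of $z$ and $w$, so $S$ has weight $4$. The only entries $S_{jk}$, $j\leq k$, which can be nonzero are therefore
\[
S_{04}\;,\quad S_{22}\;,\quad S_{28}\;,\quad S_{37}\;,\quad S_{46}\;,\quad S_{55}\;,\quad S_{88}\;.
\]

Two of them vanish. Indeed, $\wp(z-w)=\sum_{m\geq0}(m+1)\,e_{m+2}(z)\,w^m$ for small $w$, and the polar part of $e_k$ is $w^{-k}$. Taking the coefficient of $w^{-j}$, $j\geq2$, in (\ref{S}) gives
\[
\sum_kS_{kj}\,e_k=\sum_{k\geq j}(k-j+1)\,q_k\,e_{k-j+2}\;.
\]
For $j=7$ and $j=2$ the right side is, by (\ref{ids}),
\begin{gather*}
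35(e_3e_6-e_2e_7)+98e_3=0\;,\\
252e_2+216e_3e_5-531e_4^2+210(e_6e_8-e_7^2)+343e_8=70e_8\;,
\end{gather*}
respectively. Hence $S_{37}=S_{22}=0$.

Put $\rho=|f[\mu]|$. The formula for $f$ shows that, with constants independent of $N$ and $\mu$,
\[
\mu_0,\mu_2=O(\rho)\;,\quad\mu_5,\mu_8=O(\rho/N)\;,\quad\mu_4=O(\rho/N^2)\;,\quad\mu_6=O(N\rho)\;.
\]
Each of the remaining products $\mu_0\mu_4$, $\mu_2\mu_8$, $\mu_4\mu_6$, $\mu_5^2$, $\mu_8^2$ is thus $O(\rho^2/N)$. For large $N$ inequality (\ref{crit1}) holds, and the surface is stable by Proposition \ref{prop-crit}. $\Box$

\subsection{Branched surface in $\R^5$}

{\it Proof of Theorem \ref{thm-one} (b).} Take
\[
f=\big([N^2,\ 7/N^2],\ \ [Ne_4,\ -e_2/N],\ \ e_3\big)\;.
\]
Then $\la f,f\ra=0$ by (\ref{ids}). The function $\la f(z),f(w)\ra$ is nonzero, is independent of $N$, and has weight $0$. So $S$ has weight $2$, and only $S_{02}$ and $S_{44}$ can be nonzero. Now $\mu_0=O(\rho/N^2)$, $\mu_2=O(N\rho)$ and $\mu_4=O(\rho/N)$. Hence (\ref{crit1}) holds for large $N$, and $I\geq0$.

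It remains to close the periods. Let $h$ lie in the span of $e_0,e_2,\dots,e_6$, which has real dimension $12$. The differential $\omega=hf\,dz$ has a single pole and hence no residue. Its periods are imaginary if $h$ satisfies $10$ real linear equations, so a nonzero solution exists. The pole of $\omega$ has order at least $4$, so the surface (\ref{W}) is complete; it is branched at the zeros of $h$. Multiplication by $h$ affects neither the form (\ref{I}) nor the failure of (\ref{iso}). $\Box$

\section*{Open problems}

Theorem \ref{thm-one} determines the least genus of a complete stable non-holomorphic surface of finite total curvature, but for immersed surfaces it does not determine the least dimension. We do not know whether such immersions exist in $\R^n$ for $5\leq n\leq8$. Part (b) of the theorem shows that the Gauss map alone gives no obstruction there.

In flat tori, a stable non-holomorphic surface has genus at least four. Indeed, stable hyperelliptic surfaces are holomorphic \cite{M2}, and a non-hyperelliptic canonical curve of genus three lies on no quadric. It remains to decide whether genus four occurs in dimension five.

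\end{document}
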